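# Simply connected 4-manifolds at bounded distance from the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sigma\ge1$ and $n\ge\min\{\sigma+25,\ 8\lceil\sigma/3\rceil\}$. We show that $(2n-1)\mathbb{CP}^2\#(2n-1-\sigma)\overline{\mathbb{CP}}{}^2$ has infinitely many irreducible symplectic and infinitely many irreducible non-symplectic smooth structures. We also show that every lattice point with $0\le c_1^2\le 9\chi-25$ is realized by a simply connected minimal symplectic 4-manifold. The main step is to construct, for every $\chi\ge 9$, a simply connected minimal complex surface of general type with $K^2=9\chi-22$ or $K^2=9\chi-24$.

## 1. Introduction

For a closed oriented 4-manifold with Euler characteristic $e$ and signature $\sigma$, put $\chi=(e+\sigma)/4$ and $c_1^2=2e+3\sigma=8\chi+\sigma$. The manifold
$$P(n,\sigma)=(2n-1)\mathbb{CP}^2\,\#\,(2n-1-\sigma)\overline{\mathbb{CP}}{}^2$$
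has $\chi=n$ and signature $\sigma$. Its distance from the Bogomolov–Miyaoka–Yau (BMY) line is $9\chi-c_1^2=n-\sigma$.

A 4-manifold has the *$\infty^2$-property* if it is homeomorphic to infinitely many pairwise non-diffeomorphic irreducible symplectic 4-manifolds, and also to infinitely many pairwise non-diffeomorphic irreducible non-symplectic ones.

### Previous results

Akhmedov and Sakallı [AS] proved the $\infty^2$-property for $P(n,\sigma)$ with $\sigma=0,1,2,3$ and $n\ge12,14,13,15$ respectively. In signature zero, Baykur and Hamada [BH] reached $n\ge5$, and the recent preprints [B, APY] go down to $n=2$. We add nothing to that case.

In small positive signature, the best bounds I know are those of Akhmedov, Sakallı and Yeung [ASY] for $\sigma=1,2$, and of [AS] for $\sigma=3$; see also the comparison in [APSY].

| | $\sigma=1$ | $\sigma=2$ | $\sigma=3$ |
|---|---|---|---|
| [AS] | $n\ge14$ | $n\ge13$ | $n\ge15$ |
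| best previous | $n\ge9$ | $n\ge10$ | $n\ge15$ |
| this paper | $n\ge8$ | $n\ge8$ | $n\ge8$ |

Bounds for general $\sigma$ are given in [AHP, AP2]. Roulleau and Urzúa [RU] constructed simply connected complex surfaces with $c_1^2/\chi\to9$, and these are applied to spin symplectic geography in [FHP]. In all of these families $9\chi-c_1^2$ is unbounded.

Rito and Roulleau [RR] constructed an infinite tower of surfaces over a quotient of the Cartwright–Steger surface. After the first, they lie on the line $K^2=9\chi-18$. They checked by computer that the first five are simply connected, and left the rest open. To my knowledge, no sequence of simply connected symplectic 4-manifolds with $\chi\to\infty$ and $9\chi-c_1^2$ bounded above was known.

### New results

**Theorem 1.** *Let $\sigma\ge1$. Then $P(n,\sigma)$ has the $\infty^2$-property for every*
$$n\ \ge\ \min\{\,\sigma+25,\ \ 8\lceil \sigma/3\rceil\,\}.$$

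**Theorem 2.** *For every integer $\chi\ge9$ there is a simply connected minimal complex projective surface of general type with holomorphic Euler characteristic $\chi$ and*
$$K^2=9\chi-22\quad(\chi\text{ odd}),\qquad K^2=9\chi-24\quad(\chi\text{ even}).$$

**Corollary 3.** *Every pair of integers $(\chi,c)$ with $0\le c\le9\chi-25$ is the pair $(\chi,c_1^2)$ of a closed simply connected minimal symplectic 4-manifold.*

The conjectural symplectic BMY inequality would force $n\ge\sigma$ in Theorem 1. If it holds, Theorem 1 is optimal in every positive signature up to the additive constant 25. I do not claim a record in every individual signature. For some intermediate values, such as $\sigma=12$ in [ASY], earlier constructions give a smaller $n$.

### Method

The quotient of the Cartwright–Steger surface by its automorphism group fibres over the Euclidean orbifold $S^2(3,3,3)$. We pull this fibration back by maps $\mathbb P^1\to\mathbb P^1$ of large degree that are orbifold coverings except at two points. The distance to the BMY line then stays bounded. The two exceptional points allow the pulled-back fibration to keep the whole monodromy group, and this controls $\pi_1$. Base change as a tool in geography goes back to Sommese [So]. The tower in [RR] uses genuine orbifold coverings.

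For $n=8$ we combine the nodal curve used in [ASY] with a pattern of Luttinger surgeries from [BH]. The vanishing cycle of the node starts the collapse of the fundamental group, so the second summand need not be simply connected.

The facts we quote about the Cartwright–Steger surface are listed as (X1)–(X6). Several were established by their authors with computer assistance. No further machine computation is used here.

## 2. The complex surfaces

### 2.1. The Cartwright–Steger surface

Let $X$ be the Cartwright–Steger surface [CS].

* **(X1)** $X$ is a smooth compact ball quotient with $K_X^2=9$, $e(X)=3$ and $H_1(X;\mathbb Z)=\mathbb Z^2$. Its Albanese map $X\to E$ is a fibration of genus 19 over an elliptic curve [CKY].
* **(X2)** $X$ has an automorphism $\rho$ of order 3, which acts on $E$ with three fixed points. It has nine fixed points on $X$. Three are of type $\frac13(1,1)$ and lie on one invariant fibre. Each of the other two invariant fibres contains three of type $\frac13(1,2)$ [CKY, KY].
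* **(X3)** The Albanese fibration is stable [KY], and its three invariant fibres are smooth [Ri].
* **(X4)** $X_1=X/\langle\rho\rangle$ is simply connected. This is due to Cartwright and Steger; see [K] and [RR, §2].

Since $e(X)=3$, the fibres have three nodes in total. By (X3) these lie on three distinct fibres permuted by $\rho$.

The induced genus-19 fibration $X_1\to E/\langle\rho\rangle=\mathbb P^1$ therefore has four special values $p_0,p_1,p_2,p_3$. The points of type $\frac13(1,1)$ lie over $p_0$, and those of type $\frac13(1,2)$ lie over $p_1$ and $p_2$. The fibre over $p_3$ has one node.

Write $F$ for a general fibre. The map $X\to X_1$ is étale in codimension one, so $K_{X_1}$ is ample, with $K_{X_1}^2=3$ and $K_{X_1}\cdot F=36$.

Put $\Omega=\mathbb P^1\setminus\{p_0,\dots,p_3\}$. Choose standard generators $x_0,\dots,x_3$ of $\pi_1(\Omega,b)$, where $x_i$ encircles $p_i$ and $x_0x_1x_2x_3=1$. By (X3), the monodromies of $x_0^3,x_1^3,x_2^3$ in the mapping class group of $F$ are trivial.

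### 2.2. The base changes

We define permutations of $\{1,\dots,d\}$, composed from right to left.

*Family I: $d=3k+2$, $k\ge0$.*
$$\begin{aligned}
s_0&=(1)\,(2,3,4)(5,6,7)\cdots(3k-1,3k,3k+1)\,(d),\\
s_1&=(1,2)\,(3,4,5)(6,7,8)\cdots(3k,3k+1,3k+2),\\
s_0s_1&=(1,3,2)(4,6,5)\cdots(3k-2,3k,3k-1)\,(d-1,d).
\end{aligned}$$

*Family II: $d=3k+1$, $k\ge1$.*
$$\begin{aligned}
s_0&=(1)\,(2,3,4)(5,6,7)\cdots(3k-1,3k,3k+1),\\
s_1&=(1,2)\,(3,4,5)\cdots(3k-3,3k-2,3k-1)\,(d-1,d),\\
s_0s_1&=(1,3,2)(4,6,5)\cdots(3k-2,3k,3k-1)\,(d).
\end{aligned}$$

In both cases $s_0$ and $s_1$ generate a transitive group. Send $x_0,x_1,x_2,x_3$ to $s_0,\ s_1,\ (s_0s_1)^{-1},\ 1$. The Riemann existence theorem gives a connected branched cover of $\mathbb P^1$ of degree $d$. Its total ramification is $2d-2$, so it is a map $u:\mathbb P^1\to\mathbb P^1$.

The map $u$ is unramified over $p_3$. All points over $p_0,p_1,p_2$ have local degree 3, except for four points with the following local degrees.

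| | over $p_0$ | over $p_1$ | over $p_2$ |
|---|---|---|---|
| Family I | $1,\ 1$ | $2$ | $2$ |
| Family II | $1$ | $2,\ 2$ | $1$ |

Let $X_d$ be the normalization of the pullback of $X_1\to\mathbb P^1$ by $u$. Let $h:X_d\to X_1$ be the induced finite map of degree $d$, and let $r:Y_d\to X_d$ be the minimal resolution.

**Local structure.** Fix $i\in\{0,1,2\}$. Let $\mathcal X\to\{|t|<\epsilon\}$ be the Albanese fibration near the corresponding invariant fibre $F_i$. Replacing $\rho$ by its inverse if necessary, $\rho$ acts by $t\mapsto\omega t$, where $\omega=e^{2\pi \sqrt{-1}/3}$. Then $z=t^3$ is a coordinate at $p_i$. Consider a point over $p_i$ at which $u$ is given by $z=w^m$.

* If $m=3$, then $X_d$ is locally $\mathcal X$. The fibre is smooth, and $h$ is étale in codimension one.
* If $m=1$, then $X_d$ is locally $\mathcal X/\langle\rho\rangle$, and $h$ is a local isomorphism.
* If $m=2$, let $\mathcal X'$ be the smooth family obtained from $\mathcal X$ by setting $t=v^2$. Then $X_d$ is locally the quotient of $\mathcal X'$ by $(x,v)\mapsto(\rho x,\omega^2v)$, with $w=v^3$. The map $h$ has ramification index 2 along the reduced fibre.

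The case $m=2$ occurs only for $i=1,2$. At a fixed point on $F_i$, the action of $\rho$ is then $(t,\zeta)\mapsto(\omega t,\omega^2\zeta)$. The new action is $(v,\zeta)\mapsto(\omega^2v,\omega^2\zeta)$. So the three singular points of $X_d$ on such a fibre have type $\frac13(1,1)$.

For $m=1,2$ the reduced fibre of $X_d$ is $F_i/\langle\rho\rangle$, which has genus 6 by Riemann–Hurwitz. Thus the singular fibres of $Y_d$ are $d$ one-nodal fibres and four fibres of the following types.

* **Type A** resolves three points of type $\frac13(1,1)$. It is $3C+S_1+S_2+S_3$, where $C$ has genus 6 and the $S_j$ are disjoint $(-3)$-spheres, each meeting $C$ transversally once. Since $C\cdot F=0$, we have $C^2=-1$. The Euler characteristic is $-7$.
* **Type B** resolves three points of type $\frac13(1,2)$. It consists of a genus-6 curve and three chains of two $(-2)$-spheres. The Euler characteristic is $-4$.

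Family I has four fibres of type A. Family II has three of type A and one of type B.

### 2.3. Invariants

**Proposition 4.** *$Y_d$ is a minimal surface of general type with the following invariants.*

| | $K^2$ | $e$ | $\chi$ | $9\chi-K^2$ |
|---|---|---|---|---|
| Family I | $3d+44$ | $d+44$ | $(d+22)/3$ | $22$ |
| Family II | $3d+45$ | $d+47$ | $(d+23)/3$ | $24$ |

*Proof.* In each family exactly two points have $m=2$. The reduced fibre over each is numerically $\frac13F$. The ramification formula gives
$$K_{X_d}\equiv h^*K_{X_1}+\tfrac23F .$$
So $K_{X_d}$ is ample, and $K_{X_d}^2=3d+\frac43\cdot36=3d+48$.

We have $K_{Y_d}\equiv r^*K_{X_d}-\frac13\sum S_j$, where the sum runs over all exceptional $(-3)$-spheres. Each such sphere lowers $K^2$ by $\frac13$. There are 12 of them in Family I and 9 in Family II, which gives the stated $K^2$.

A smooth fibre has Euler characteristic $-36$. If there are $n_A$ fibres of type A and $n_B$ of type B, then
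$$e(Y_d)=-72+d+29n_A+32n_B .$$
This gives $e$, and Noether's formula gives $\chi$. Since $\chi\ge2$, we have $p_g>0$. Together with $K^2>0$, this shows that $Y_d$ is of general type.

Suppose that $G$ is a $(-1)$-curve, and put $m_j=G\cdot S_j\ge0$. The map $r$ does not contract $G$, so
$$\sum m_j=3+3\,r^*K_{X_d}\cdot G>3 .$$
Let $H=\sum_{m_j>0}(S_j+m_jG)$. Then $H\cdot G=0$, and $H\cdot S_i=-3+m_i\sum m_j>0$ whenever $m_i>0$. So $H$ is nef and $H^2>0$. Since $K_{Y_d}$ is big, $K_{Y_d}\cdot H>0$. But
$$K_{Y_d}\cdot H=\sum_{m_j>0}(1-m_j)\le0,$$
a contradiction. ∎

### 2.4. Fundamental groups

In Family I, let $F_*$ be the type A fibre over the point corresponding to the cycle $(d)$ of $s_0$.

**Proposition 5.**

1. *The map $\pi_1(F)\to\pi_1(Y_d)$ is onto, and $\pi_1(Y_d)$ is cyclic of order dividing 36. In Family I the same holds for $Y_d\setminus F_*$.*
2. *If $\gcd(d,6)=1$, then $Y_d$ is simply connected.*

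*Proof.* The resolution replaces cones by simply connected plumbings. It therefore does not change $\pi_1$, even after fibres are deleted, and we may work with $X_d$.

The preimage of a small disc about a point of the base deformation retracts to the central fibre. The map from $\pi_1(F)$ to the fundamental group of this neighbourhood is onto. This is clear for smooth and nodal fibres. For the other fibres it is the map $\pi_1(F_i)\to\pi_1(F_i/\langle\rho\rangle)$, which is onto because $\rho$ has a fixed point on $F_i$. Call its kernel the *local kernel*.

It follows in the standard way (cf. [N, Lemma 1.5]) that for any complement $U$ of a finite set in the base, the sequence
$$\pi_1(F)\to\pi_1(X_d|_U)\to\pi_1(U)\to1\tag{1}$$
is exact. This proves the surjectivity statements.

*Step 1: the fibration on $X_1$.* Let $F$ be the fibre over $b$. A path $\ell$ in $\Omega$ from $b$ to a point near $p_i$ transports the local kernel at $p_i$ to a normal subgroup $N(\ell)\subset\pi_1(F)$. For fixed $i$, these subgroups form a single orbit of the monodromy group. Let $N$ be the subgroup generated by all the $N(\ell)$, for all four values of $i$.

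Choose a point $\infty\in\Omega\setminus\{b\}$, and let $V$ be the complement in $X_1$ of the fibre $F_\infty$. Van Kampen's theorem gives $\pi_1(V)=\pi_1(F)/N$.

By (X4), $\pi_1(V)$ is normally generated by a meridian $\mu$ of $F_\infty$. A neighbourhood of $F_\infty$ is a product, so $\mu$ commutes with the image of $\pi_1(F)$, which is the whole group. Hence $\pi_1(V)=\langle\mu\rangle$.

On the resolution of $X_1$, a 2-cycle representing the canonical class meets $F_\infty$ algebraically 36 times. So $\mu^{36}=1$. Thus $\pi_1(F)/N$ is cyclic of order dividing 36.

*Step 2: $N$ dies after base change.* Identify $F$ with the fibre of $X_d$ over the point of $u^{-1}(b)$ labelled 1. Let $N'$ be the kernel of $\pi_1(F)\to\pi_1(X_d\setminus F_*)$ in Family I, and of $\pi_1(F)\to\pi_1(X_d)$ in Family II.

A loop in $F$ is freely homotopic in the total space to its parallel transport. So $N'$ is invariant under the monodromy of the pulled-back fibration. The loops $x_0$, $x_1^2$ and $x_3$ fix the label 1, so they lift to closed loops. The monodromy of $x_1$ equals that of $(x_1^2)^2$, and $x_0,x_1,x_3$ generate $\pi_1(\Omega)$. Therefore $N'$ is invariant under the entire monodromy group of $X_1\to\mathbb P^1$.

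Over each of $p_0,\dots,p_3$ there is a point of local degree 1 or 2, other than the point under $F_*$. At such a point $h$ is a homeomorphism on the central fibre, so it is a homotopy equivalence between the fibre neighbourhoods. The two local kernels therefore agree. Hence, for each $i$, the group $N'$ contains at least one subgroup $N(\ell)$ belonging to $p_i$. By invariance it contains all of them. So $N\subset N'$, which proves part 1.

*Step 3: the remaining cyclic group.* Suppose that $\pi_1(X_d)\neq1$. Then it surjects onto $\mathbb Z/p$ for a prime $p\in\{2,3\}$ dividing the order of $\mu$. Let $W=h^{-1}(V)$, the complement of $d$ smooth fibres. Consider the two homomorphisms
$$\theta:\pi_1(W)\to\pi_1(V)\to\mathbb Z/p\quad(\mu\mapsto1),\qquad \theta':\pi_1(W)\to\pi_1(X_d)\to\mathbb Z/p .$$
Their restrictions to $\pi_1(F)$ are onto and factor through the cyclic group $\pi_1(F)/N$. After multiplying $\theta'$ by a unit, these restrictions agree.

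By (1), $\theta-\theta'$ descends to $\pi_1(\mathbb P^1\setminus u^{-1}(\infty))$. It takes the value 1 on a small positive loop about each of the $d$ punctures. These loops sum to zero in homology, so $p$ divides $d$. This proves part 2. ∎

**Proof of Theorem 2.** For odd $\chi\ge9$, take $d=3\chi-22$ in Family I. For even $\chi\ge10$, take $d=3\chi-23$ in Family II. In both cases $\gcd(d,6)=1$. Apply Propositions 4 and 5. ∎

## 3. Symplectic tools

We use the following standard results.

**(S1) Sums** [G, MW, U]. Two closed symplectic 4-manifolds can be summed along connected symplectic surfaces of the same genus $g\ge1$ and opposite squares. After rescaling one form, the surfaces may be identified by any isotopy class of orientation-preserving diffeomorphism. Signatures add, and $\chi=\chi_1+\chi_2+g-1$.

The two pieces meet along a circle bundle over the surface. The preimage in this bundle of a simple closed curve is a Lagrangian torus, called a rim torus.

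By Usher's theorem, the sum is minimal if neither surface complement contains a symplectic $(-1)$-sphere and neither surface is a section of an $S^2$-bundle structure on its ambient manifold.

**(S2) Luttinger surgery** [ADK, HL]. Luttinger surgery on a Lagrangian torus along a curve, with coefficient 1, gives a symplectic manifold. It preserves $e$, $\sigma$, minimality and the symplectic Kodaira dimension. The new fundamental group is that of the torus complement modulo one relation, which equates the Lagrangian push-off of the curve with a meridian or its inverse.

**(S3) Perturbation** [G, Lemma 1.6]. Disjoint Lagrangian tori that are linearly independent in real homology become symplectic after a small perturbation of the form. In particular this applies to a Lagrangian torus with simply connected complement. Its meridian is null-homologous, so it has a homological dual.

**(S4) Knot surgery** ([FS]; stated in this form in [AHP] and [AS, §3.3]). Let $Z$ be a closed simply connected minimal symplectic 4-manifold with $b_2^+>1$. If $Z$ contains a square-zero symplectic torus with simply connected complement, then $Z$ has the $\infty^2$-property.

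**(S5) Smoothing nodes.** Let $C_0\subset Z$ be a connected nodal symplectic surface that is complex near its nodes. Replacing each node $\{zw=0\}$ by an annulus $\{zw=\epsilon\}$ gives a homologous symplectic surface $\Sigma$. The groups $\pi_1(\Sigma)$ and $\pi_1(C_0)$ have the same image in $\pi_1(Z)$.

The complement of the annulus in a small ball has fundamental group $\mathbb Z$, generated by a meridian. So by van Kampen's theorem, $\pi_1(Z\setminus\Sigma)$ is a quotient of $\pi_1(Z\setminus C_0)$.

### Product tori

The next lemma is a basepoint-free form of the calculations in [BK, FPS].

Let $A$ and $B$ be closed oriented surfaces of positive genus, with standard systems of curves $\{a_i,b_i\}$ and $\{\xi_j,\eta_j\}$. For a standard curve $\alpha$, let $\alpha^*$ be the unique other standard curve that meets it. Choose a disc $\Delta\subset A$ with centre $a_0$, and a point $q\in B$, away from thin annular neighbourhoods of the standard curves.

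Let $\mathcal L$ be a set of pairs $(\alpha,\beta)$ of standard curves on $A$ and $B$. Call $\mathcal L$ *admissible* if it never contains both $(\alpha,\beta)$ and $(\alpha^*,\beta^*)$. For each pair in $\mathcal L$, let $T(\alpha,\beta)\subset A\times B$ be a product of parallel copies of $\alpha$ and $\beta$, using different copies for different pairs.

These tori are Lagrangian for a product form, and they miss $A\times\{q\}$ and $\Delta\times B$. If $\mathcal L$ is admissible, they are disjoint. Let $U$ be their complement. We regard standard curves as the loops $\alpha\times\{q\}$ and $\{a_0\}\times\beta$ in $U$. Given a quotient group of $\pi_1(U)$, say that a loop *dies* if its conjugacy class is trivial in that quotient.

**Lemma 6.** *Let $\mathcal L$ be admissible, and fix a quotient of $\pi_1(U)$.*

1. *The Lagrangian push-offs of the two factors of $T(\alpha,\beta)$ are freely homotopic in $U$ to $\alpha$ and $\beta$.*
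2. *If $\alpha^*$ or $\beta^*$ dies, then the meridian of $T(\alpha,\beta)$ dies.*
3. *If all meridians die, the quotient factors through $\pi_1(A\times B)$.*

*Proof.* Let $\alpha'$ be a new parallel copy of any standard curve $\alpha$. The loop $\alpha'\times\{y\}$ lies in $U$ unless $y$ lies on the second factor of a torus of the form $T(\alpha^*,\beta)$. Those second factors are copies of distinct standard curves, so their complement in $B$ is connected. We can therefore move $y$ to $q$. Thus every such loop in $U$ is freely homotopic to $\alpha$. The same holds with the factors exchanged. This proves part 1.

A product of new copies of $\alpha^*$ and $\beta^*$ meets $T(\alpha,\beta)$ transversally once and misses the other tori. So the meridian is a commutator of two loops, which by the previous paragraph are freely homotopic to $\alpha^*$ and $\beta^*$. This proves part 2.

Part 3 holds because the meridians normally generate the kernel of $\pi_1(U)\to\pi_1(A\times B)$. ∎

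### Good manifolds

Call a closed minimal symplectic 4-manifold $Z$ with $b_2^+>1$ *good* if it contains a square-zero symplectic torus $T$ such that:

* $Z\setminus T$ is simply connected;
* $Z\setminus T$ contains a closed oriented surface of odd square.

Let $\mathcal G$ be the set of pairs $(\chi,\sigma)$ of good manifolds. A good manifold is simply connected and has odd intersection form. By Freedman's theorem [Fr] and (S4),
$$(n,\sigma)\in\mathcal G\ \Longrightarrow\ P(n,\sigma)\text{ has the }\infty^2\text{-property}.\tag{2}$$

The following is a variant of the torus-sum arguments in [ABBKP, AP1].

**Lemma 7.** *$\mathcal G$ is closed under addition, and under adding $(1,0)$.*

*Proof.* Sum two good manifolds along their tori, and let $T$ be a parallel copy of the summing torus. The complement of $T$ consists of two simply connected pieces attached to $T^2\times(\text{pair of pants})$ along two of its boundary components. These two components generate its fundamental group, so the complement is simply connected. The sum is minimal by (S1), and the odd surfaces survive. So the sum is good.

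For the second claim, take $A$ and $B$ of genus 2. Following [FPS], use the admissible set consisting of $(a_2,\eta_1)$, $(a_2,\xi_2)$ and the six pairs below. Perform Luttinger surgery on those six.

| torus | $(a_1,\xi_1)$ | $(b_1,\xi_1)$ | $(a_2,\xi_1)$ | $(a_1,\xi_2)$ | $(a_1,\eta_2)$ | $(b_2,\xi_2)$ |
|---|---|---|---|---|---|---|
| along | $a_1$ | $b_1$ | $\xi_1$ | $\xi_2$ | $\eta_2$ | $b_2$ |

The result is minimal and has $(\chi,\sigma)=(1,0)$. The tori $T_1=T(a_2,\eta_1)$ and $T_2=T(a_2,\xi_2)$ are independent in homology, as the dual tori in the proof of Lemma 6 show. Make them symplectic by (S3). Sum along $T_1$ with a good manifold, and call the result $Z'$.

The group $\pi_1(Z'\setminus T_2)$ is a quotient of $\pi_1(U)$ in which $a_2$, $\eta_1$ and the meridian of $T_1$ die. Now apply Lemma 6 and the surgery relations.

* Since $\eta_1$ dies, so do $a_1,b_1,\xi_1$.
* Since $b_1$ dies, so do $\xi_2,\eta_2$.
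* Since $\eta_2$ dies, so does $b_2$.

All standard curves die, hence so do all meridians, and the group is trivial. The sum is minimal and the odd surface survives, so $Z'$ is good. ∎

## 4. Good manifolds on the line $c_1^2=9\chi-25$

**Proposition 8.** *$(\sigma+25,\sigma)\in\mathcal G$ for every $\sigma\ge-14$.*

*Proof.* Let $Y=Y_d$ in Family I, with $d=3\sigma+44$. By Proposition 4, $Y$ has signature $\sigma$ and $\chi(Y)=\sigma+22$. Give $Y$ a Kähler form. As a minimal surface of general type, it is symplectically minimal.

*The first surface.* Smooth the three nodes of the reduced fibre $C\cup S_1\cup S_2\cup S_3$ of $F_*$. This gives a symplectic surface $\Sigma$ of genus 6 and square $-1-9+6=-4$. By Proposition 5 and (S5), $\pi_1(Y\setminus\Sigma)$ is cyclic.

The surjection $\pi_1(F)\to\pi_1(Y)$ factors through a neighbourhood of $F_*$. So $H_1(\Sigma)$ surjects onto the cyclic group $H_1(Y)$. By Smith normal form, some primitive class $v\in H_1(\Sigma)$ maps to a generator.

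*The second surface.* Let $A$ have genus 3, and put $R=A\times\mathbb P^1$. Then $\chi(R)=-2$ and $\sigma(R)=0$. Smooth the two nodes of
$$(A\times\{0\})\cup(\{a_0\}\times\mathbb P^1)\cup(A\times\{\infty\}).$$
This gives a symplectic surface $\Sigma'$ of genus 6 and square 4.

Write $a_i^0$ and $a_i^\infty$ for the two copies of $a_i$ on $\Sigma'$. Put $c=a_1^\infty$ and $v'=[a_2^0]-[a_2^\infty]$. The curve $c$ is nonseparating. The class $v'$ is primitive, is carried by $\Sigma'\setminus c$, and vanishes in $H_1(R)$.

We need two facts about the complement of $\Sigma'$.

* (a) By (S5), $\pi_1(R\setminus\Sigma')$ is a quotient of $\pi_1((A\setminus\{a_0\})\times\mathbb C^*)$. So it is generated by loops in the normal circle bundle of $\Sigma'$ over $(A\setminus\Delta)\times\{0\}$, which is a subset of $\Sigma'\setminus c$.
* (b) The surface $A\times\{1\}$ meets $\Sigma'$ transversally once. So the meridian is null-homologous, and $H_1(R\setminus\Sigma')=H_1(R)$.

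*The sum.* The mapping class group acts transitively on primitive homology classes. So we can form the symplectic sum $Z=Y\#_{\Sigma=\Sigma'}R$ with $v$ identified with $v'$. It has signature $\sigma$, and
$$\chi(Z)=(\sigma+22)-2+5=\sigma+25 .$$
Both summands are minimal, and neither is an $S^2$-bundle over a genus-6 surface. So $Z$ is minimal.

Let $T$ be the rim torus over $c$. Then $Z\setminus T$ is the union of the two surface complements, glued along the circle bundle over the connected surface $\Sigma'\setminus c$. By (a) and van Kampen's theorem, $\pi_1(Z\setminus T)$ is a quotient of $\pi_1(Y\setminus\Sigma)$. It is therefore cyclic.

By (b), the meridian of $\Sigma$ vanishes in this abelian group. So the group is a quotient of $H_1(Y)$, and is generated by $v$. But $v$ is identified with $v'$, which also vanishes by (b). Hence $Z\setminus T$ is simply connected.

Make $T$ symplectic by (S3). A $(-3)$-sphere in another type A fibre lies in $Z\setminus T$, and $b_2^+(Z)=2\chi(Z)-1>1$. So $Z$ is good. ∎

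## 5. Good manifolds with $\chi=8$

Put $\Pi=\pi_1(X)$. We use two more known facts.

* **(X5)** $X$ contains an irreducible curve $D$ of geometric genus 4 with $D^2=-1$, whose only singularity is one node [CKY]. The image of $\pi_1(D)$ in $\Pi$ is the index-four subgroup $\Pi'=\ker(\Pi\to H_1(X;\mathbb Z/2))$. See [ASY, Proposition 1] and [AY, Proposition 6.3].
* **(X6)** [CKY] $\Pi$ is generated by three elements $\gamma_1,\gamma_2,\gamma_3$, and its abelianization is defined by the single relation $3\gamma_1-2\gamma_2+7\gamma_3=0$. The order-three symmetry of $X$ induces an automorphism $J$ of $\Pi$ with $J^3=1$ and
$$J\gamma_1=\gamma_3\gamma_2^{-3}\gamma_3^3\gamma_1,\qquad J\gamma_2=\gamma_3^{-1},\qquad J\gamma_3=\delta^{-1}\gamma_2^2\,\delta^{-1}\gamma_3^{-1}\delta,$$
where $\delta=\gamma_1^{-1}\gamma_2\gamma_1$. In [CKY] the generators are called $a_1,a_2,a_3$, and $J$ is conjugation by $j^4$.

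Let $M\to X$ be the fourfold cover with fundamental group $\Pi'$. It is aspherical and has $\chi(M)=\sigma(M)=4$. The curve $D$ lifts to four disjoint copies.

Smooth the node of one copy. This gives a symplectic surface $\Sigma\subset M$ of genus 5 and square $-1$, and $\pi_1(\Sigma)\to\pi_1(M)$ is onto. The vanishing cycle of the node is a nonseparating simple closed curve on $\Sigma$ that is null-homotopic in $M$.

**Lemma 9.** *$H_1(M;\mathbb Z)$ can be generated by five elements.*

*Proof.* It suffices to show that $\dim H^1(\Pi';\mathbb F_p)\le5$ for every prime $p$.

For $p=2$, let $Q$ be the quotient of $\Pi$ by the kernel of $\Pi'\to H_1(\Pi';\mathbb F_2)$. It is a finite 2-group. Since $H_1(\Pi;\mathbb F_2)$ has dimension 2, Burnside's basis theorem shows that $Q$ has two generators. By Schreier's formula, its index-four subgroup $H_1(\Pi';\mathbb F_2)$ needs at most five.

For odd $p$,
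$$H^1(\Pi';\mathbb F_p)=\bigoplus_\varepsilon H^1(\Pi;\mathbb F_p(\varepsilon)),$$
where $\varepsilon$ runs over the four characters $\Pi\to\{\pm1\}$. The trivial character contributes dimension 2. The automorphism $J$ has order three on $H_1(X)=\mathbb Z^2$, so it permutes the other three characters cyclically. It therefore suffices to show that the character $(\gamma_1,\gamma_2,\gamma_3)\mapsto(-1,1,-1)$ contributes dimension at most 1.

A cocycle is determined by its values on the three generators, and the coboundaries form a line. If the cohomology had dimension 2, every triple of values would define a cocycle. There would then be a homomorphism $\psi$ from $\Pi$ to the dihedral group $\mathbb F_p\rtimes\{\pm1\}$ sending $(\gamma_1,\gamma_2,\gamma_3)$ to $(x,1,y)$, where $x\ne y$ are reflections.

By (X6), $\psi J$ sends the generators to $(x,y,y)$, and $\psi J^2$ sends them to $(yx,\,y,\,(yx)^2)$. Hence
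$$1=\psi(\gamma_2)=\psi J^3(\gamma_2)=(yx)^{-2}.$$
This is impossible, since $yx$ has odd order $p$. ∎

**Lemma 10.** *There is a standard system $a_1,b_1,\dots,a_5,b_5$ on $\Sigma$ with two properties. The curve $a_2$ is the vanishing cycle, and the coordinate projection $H_1(\Sigma)\to\mathbb Za_1\oplus\mathbb Zb_1$ maps $\ker(H_1(\Sigma)\to H_1(M))$ onto $\mathbb Za_1\oplus\mathbb Zb_1$.*

*Proof.* Let $a_2$ be the vanishing cycle, and choose $b_2$ meeting it once. The complement of a neighbourhood of $a_2\cup b_2$ has genus 4. Its first homology $\Lambda\cong\mathbb Z^8$ is a unimodular symplectic lattice.

By Lemma 9, the image of $\Lambda$ in $H_1(M)$ needs at most five generators. By Smith normal form, the kernel of $\Lambda\to H_1(M)$ contains a rank-three direct summand of $\Lambda$. An alternating form of odd rank has nonzero radical, so this summand contains an isotropic direct summand $\langle e_1,e_2\rangle$ of rank two. Extend $e_1,e_2$ to a symplectic basis $e_1,f_1,\dots,e_4,f_4$ of $\Lambda$.

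Put $a=f_1+e_3$ and $a'=f_2+f_3$. Then $a\cdot a'=1$. The pairings of $e_1,e_2$ with $a,a'$ form the identity matrix. So the orthogonal projection maps $\langle e_1,e_2\rangle$ onto $\langle a,a'\rangle$.

Extend $a,a'$ to a symplectic basis of $\Lambda$. Realize this basis by a standard system on the genus-4 subsurface, with $[a_1]=a$ and $[b_1]=a'$. ∎

**Proposition 11.** *The pairs $(8,1)$, $(8,2)$ and $(8,3)$ belong to $\mathcal G$.*

*Proof.* Fix $\sigma\in\{1,2,3\}$. Let $A$ have genus $g=4$ if $\sigma=3$, and genus $g=3$ otherwise. Let $B=T^2$, with standard curves $\xi,\eta$.

*The surgeries.* Use the admissible set consisting of $(b_1,\eta)$ and the pairs below. Perform the listed Luttinger surgeries, and leave $T=T(b_1,\eta)$ untouched. This is a configuration from [BH, §2] with one surgery omitted.

| torus | $(b_2,\xi)$ | $(a_1,\eta)$ | $(b_2,\eta)$ | $(a_i,\eta)$, $3\le i\le g$ | $(b_i,\eta)$, $3\le i\le g$ |
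|---|---|---|---|---|---|
| along | $\xi$ | $\eta$ | $b_2$ | $a_i$ | $b_i$ |

The result $W$ has Euler characteristic and signature zero. By (S2) it is minimal of Kodaira dimension 1, so it is neither rational nor ruled.

*The surface.* We construct a symplectic surface $\Sigma'$ of genus 5 and square 1 in
$$\widehat W=W\#(4-\sigma)\overline{\mathbb{CP}}{}^2 .$$
All modifications take place in $\Delta\times T^2$.

* For $\sigma=3$, smooth the union of $A\times\{q\}$ and one torus fibre. This has genus 5 and square 2. Blow up one point on it.
* For $\sigma=1$, smooth the union of $A\times\{q\}$ and two torus fibres. This has genus 5 and square 4. Blow up three points on it.
* For $\sigma=2$, use $A\times\{q\}$, the fibre $\{a_0\}\times T^2$, and a braided torus of the kind used by Akhmedov and Park (see [AS, §5.3]).

To describe the last case, take coordinates with $a_0=0\in\Delta\subset\mathbb C$ and $q=(0,0)\in(\mathbb R/2\pi\mathbb Z)^2$. The braided torus is
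$$\{(\epsilon e^{i\lambda(t)};\,2t,\,\phi):t,\phi\in\mathbb R/2\pi\mathbb Z\},$$
where $\lambda(t+\pi)=\lambda(t)+\pi$ and $\lambda$ is constant near 0. It is embedded and symplectic, represents twice the fibre class, and misses $\{a_0\}\times T^2$. It meets $A\times\{q\}$ positively and orthogonally in two points.

The union of the three surfaces has square 6. Blow up one of those two points, and smooth the other two nodes. The result has genus 5 and square 2. Blow up one more point on it.

In every case $\Sigma'$ has a standard system that consists of the curves $a_i,b_i$ of $A\times\{q\}$ for $i\le g$, together with curves lying over $\Delta$. In every case some exceptional sphere meets $\Sigma'$ transversally once and misses $T$.

*The sum.* Form $Z=M\#_{\Sigma=\Sigma'}\widehat W$, matching this system with the one in Lemma 10. Then
$$\chi(Z)=4+0+4=8,\qquad\sigma(Z)=4-(4-\sigma)=\sigma .$$

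Since $W$ is minimal and neither rational nor ruled, the only classes of symplectic $(-1)$-spheres in $\widehat W$ are those of the blow-ups [L]. Each has nonzero intersection with $\Sigma'$. The manifold $M$ is aspherical, and neither summand is an $S^2$-bundle. So $Z$ is minimal by (S1).

*The fundamental group.* The exceptional sphere meeting $\Sigma'$ once kills the meridian of $\Sigma'$. Van Kampen's theorem then identifies $\Gamma=\pi_1(Z\setminus T)$ with the pushout of
$$\pi_1(M)\longleftarrow\pi_1(\Sigma)\longrightarrow\pi_1(W\setminus T).$$
The left arrow is onto. So $\Gamma$ is a quotient of $\pi_1(W\setminus T)$, and hence of the group $\pi_1(U)$ of Lemma 6. We apply that lemma and the surgery relations.

1. The curve $a_2$ dies, because it is the vanishing cycle.
2. Hence the meridian of $T(b_2,\xi)$ dies, and so does $\xi$.
3. Hence the meridian of every torus $T(\,\cdot\,,\eta)$ dies, including that of $T$.
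4. Hence $\eta$, $b_2$, and all $a_i,b_i$ with $3\le i\le g$ die.

All meridians have died, so $\Gamma$ is a quotient of
$$\pi_1(A\times T^2)\big/\langle\!\langle\xi,\eta,\ a_i,b_i\ (2\le i\le g)\rangle\!\rangle=\mathbb Za_1\oplus\mathbb Zb_1 .$$
In particular $\Gamma$ is abelian.

The map from $H_1(\Sigma)$ to $\mathbb Za_1\oplus\mathbb Zb_1$ is the coordinate projection, because the curves lying over $\Delta$ are combinations of $\xi$ and $\eta$. The map $H_1(\Sigma)\to\Gamma$ also factors through $H_1(M)$. By Lemma 10, $\Gamma=1$.

Make $T$ symplectic by (S3). Smoothing a second lift of $D$ gives a surface of square $-1$ in $Z\setminus T$, and $b_2^+(Z)=15$. So $Z$ is good. ∎

## 6. Conclusion

**Proof of Theorem 1.** By Proposition 8 and Lemma 7, $(n,\sigma)\in\mathcal G$ whenever $n\ge\sigma+25$.

Every $\sigma\ge1$ is a sum of $\lceil\sigma/3\rceil$ integers from $\{1,2,3\}$. So by Proposition 11 and Lemma 7, $(n,\sigma)\in\mathcal G$ whenever $n\ge8\lceil\sigma/3\rceil$. Now apply (2). ∎

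**Proof of Corollary 3.** Put $\sigma=c-8\chi$, so that $\chi\ge\sigma+25$. If $\sigma\ge-14$, use Proposition 8 and Lemma 7. All pairs with $c\ge0$ and $\sigma\le-15$ are realized in [ABBKP]. ∎
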